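# Critical-point wetting for the Ising model in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the nearest-neighbour Ising model in a half-space of $\mathbb Z^d$, with unit coupling and a field $h$ on the boundary layer. We prove that at every temperature the wetting field $h_w$ and the spontaneous magnetization $m^*$ satisfy
$$\tanh(\beta h_w)\le m^*(\beta)\tanh\beta .$$
In particular $h_w<1$, and $h_w\to0$ at the critical point. This proves the existence of the wetting transition in the three-dimensional Ising model for every $0<h<1$, and Cahn's prediction of complete wetting near criticality. We also determine $1-h_w$ to leading order at low temperature. The main tool is a new correlation inequality, a nonlinear form of the Simon–Lieb inequality.

## 1. Introduction

Deuschel and Velenik [DV] motivate their study of effective interface models by three open problems for the three-dimensional Ising model. One is to prove or disprove that the wetting transition occurs at a non-trivial value of the boundary field. We solve this problem for the Ising model itself, in all dimensions and at all temperatures below the critical one.

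### 1.1 The model

Let $d\ge2$, $\mathbb H=\mathbb Z^{d-1}\times\{1,2,\dots\}$, $W=\mathbb Z^{d-1}\times\{1\}$ and $o=(0,1)\in W$. We consider the Hamiltonian
$$-\sum_{\{x,y\}\subset\mathbb H,\ x\sim y}\sigma_x\sigma_y-h\sum_{x\in W}\sigma_x,\qquad h\ge0,$$
at inverse temperature $\beta$. Put $\Lambda_{n,N}=\{-n,\dots,n\}^{d-1}\times\{1,\dots,N\}$. Let $\langle\cdot\rangle^\pm_{n,N}$ be the Gibbs state in $\Lambda_{n,N}$ with all spins of $\mathbb H\setminus\Lambda_{n,N}$ equal to $\pm1$, and let $\langle\cdot\rangle^\pm$ be its infinite-volume limit.

The wall is *completely wet* if $\langle\cdot\rangle^-=\langle\cdot\rangle^+$. An infinitely thick film of the plus phase then separates the wall from the minus phase. Otherwise the wall is *partially wet*. Define
$$\Delta(h)=\langle\sigma_o\rangle^+-\langle\sigma_o\rangle^-,\qquad h_w(\beta)=\inf\{h\ge0:\Delta(h)=0\},\qquad \psi(h)=\int_0^h\Delta(h')\,dh' .$$
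Wetting is partial for $h<h_w$ and complete for $h>h_w$, and $\psi$ is the wall free energy (see Section 4). We write $\beta_c$, $m^*$ and $\tau$ for the critical point, the spontaneous magnetization and the axial surface tension on $\mathbb Z^d$.

### 1.2 Previous results

Fröhlich and Pfister [FP] proved that $\psi(h)\le\tau$, with equality exactly when $h\ge h_w$. They also proved
$$\tau/2\le h_w\le 1. \tag{1.1}$$
Since $\tau>0$ for $\beta>\beta_c$ [LP], one has $h_w>0$ there. The upper bound $1$ is the zero-temperature threshold. So (1.1) leaves open the possibility that raising the temperature never causes a wetting transition.

Cahn [Ca] predicted in 1977 that a wall with any preference for one phase becomes completely wet strictly below the critical temperature. For $d=2$ this follows from Abraham's exact solution [Ab].

For $d\ge3$, even the inequality $h_w<1$ is listed as open in [DV] and [BIV]. Alexander, Dunlop and Miracle-Solé [ADM] record that the existence of the wetting transition is unproved in three dimensions; see also the survey [IV]. At very low temperature, layering lines were studied by expansions in [Ba, ADM]. The formal series of [ADM] predict that, for $d=3$,
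$$2\beta(1-h_w)=e^{-8\beta}-e^{-12\beta}+O(e^{-16\beta}). \tag{1.2}$$
In comparison, (1.1) gives $0\le2\beta(1-h_w)\le(2+o(1))e^{-8\beta}$. For the solid-on-solid approximation, Chalker [Ch] proved that the transition is non-trivial, and Lacoin [La] located it at low temperature.

### 1.3 Results

Define $h_*(\beta)$ by $\tanh(\beta h_*)=m^*\tanh\beta$. By concavity of $\tanh$ on $[0,\infty)$, we have $h_*\le m^*$.

**Theorem 1.** *For every $d\ge2$ and $\beta>\beta_c$,*
$$h_w(\beta)\le h_*(\beta)\le m^*(\beta)<1 .$$
*Moreover, for $h>h_*$ there is $C=C(d,\beta,h)$ such that*
$$\langle\sigma_{(0,z)}\rangle^-_{n,n}\ \ge\ m^*-C^z/n\qquad(1\le z\le n). \tag{1.3}$$

Thus in a box of size $n$ the wetting film has thickness at least of order $\log n$.

**Corollary 2 (the wetting transition).** *Let $d\ge3$. Then $h_w(\beta)\to0$ as $\beta\downarrow\beta_c$. For every $0<h<1$ there are $\beta_c<\beta_1\le\beta_2<\infty$ such that wetting is complete for $\beta_c<\beta<\beta_1$ and partial for $\beta>\beta_2$.*

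*Proof.* The function $m^*$ is right-continuous, and $m^*(\beta_c)=0$ by [ADS] (and earlier [AF] for $d\ge4$). Theorem 1 therefore gives $h_w\to0$ as $\beta\downarrow\beta_c$. By Theorem 4(b) below, $h_w\to1$ as $\beta\to\infty$. ∎

Cahn's prediction also holds for walls with a modified coupling, and for disordered walls, however dilute.

**Theorem 3.** *Let $d\ge2$. Give the edges inside $W$ an arbitrary coupling $J_s\ge0$, and replace $h$ by i.i.d. fields $h_x\in[0,\infty)$, $x\in W$. If*
$$\mathbb E\,e^{-2\beta h_o}<\frac{1-m^*}{1+m^*},$$
*then wetting is almost surely complete. In particular, if $\mathbb P(h_o>0)>0$, this holds for all $\beta>\beta_c$ close enough to $\beta_c$.*

The next result locates the transition in two limits.

**Theorem 4.** *Put $\varepsilon=e^{-4(d-1)\beta}$.*

(a) *For $d\ge2$ and $\beta>\beta_c$,*
$$2\beta(1-h_w)\ge\log\frac{1+\varepsilon}{1+\varepsilon e^{-4\beta}} .$$

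(b) *For fixed $d\ge3$, as $\beta\to\infty$,*
$$2\beta(1-h_w)=\varepsilon\,\bigl(1+O(\beta e^{-4\beta})\bigr).$$

(c) *Fix $\alpha>1$ and let $\beta=\alpha/(2d)$. Then $h_w/m^*\to1$ as $d\to\infty$.*

Part (b) proves the first term of (1.2), and the bound in (a) agrees with both terms. Part (c) shows that $h_w\le m^*$ cannot be improved by a dimension-independent factor.

Theorems 1 and 3 rest on the following inequality. Let $G=(V,E)$ be a finite graph, possibly with multiple edges, with couplings $J_e\ge0$. For $b\in\mathbb R^V$, let $\langle\cdot\rangle_{G,b}$ be the Ising measure with weight
$$\exp\Bigl(\sum_{e=xy\in E}J_e\sigma_x\sigma_y+\sum_{x\in V}b_x\sigma_x\Bigr).$$
For $S\subset V$, let $G[S]$ be the induced subgraph. Let $\partial S$ be the set of edges $e=xy$ with $x\in S$ and $y\notin S$.

**Theorem 5 (nonlinear Simon–Lieb inequality).** *Let $b\ge0$ and $S\subset V$. For $x\in S$ put*
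$$u_x=\sum_{e=xy\in\partial S}\operatorname{artanh}\bigl(\langle\sigma_y\rangle_{G,b}\tanh J_e\bigr).$$
*Then for every $a\in S$,*
$$\langle\sigma_a\rangle_{G,b}\le\langle\sigma_a\rangle_{G[S],\,b+u}.$$

In particular, replacing the spins outside $S$ by their means increases every magnetization in $S$. To first order in a field supported outside $S$, Theorem 5 is the Simon–Lieb inequality [Si, Li]. Mean-field bounds on the magnetization were proved by Thompson [Th], and extended to clusters of two and three sites by Siu [Siu].

**Idea of the proof of Theorem 1.** We contract the far boundary of a box to a single spin $a$. The wall free energy then becomes the log-odds of $\sigma_a$. Start from the wall with $h=1$, and use Theorem 5 to cut off a thick slab next to it. The slab is replaced by a field close to $h_*$, and what remains is again a half-space. So a wall with field close to $h_*$ is already as effective as the wall with field $1$. The magnetization of $a$ is exponentially close to $1$, which is why a nonlinear inequality is needed.

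## 2. Tools

We use the following results for finite ferromagnets. See [FV, Gr] for the classical ones.

* **FKG.** For any field, increasing functions are positively correlated. Hence the measure increases stochastically with the field and with the boundary condition.
* **Griffiths.** For $b\ge0$, the expectation of a product of spins is nonnegative and nondecreasing in all couplings and fields.
* **GHS** [GHS]. For $b\ge0$ and all $a,x,y$, we have $\partial^2\langle\sigma_a\rangle_{G,b}/\partial b_x\partial b_y\le0$.
* **Edwards–Sokal coupling.** For $b\ge0$, join each $x$ to a ghost vertex with coupling $b_x$, and let $\omega$ be the corresponding random-cluster configuration. Give spin $+1$ to the cluster of the ghost and independent fair signs to the other clusters. The resulting spins have law $\langle\cdot\rangle_{G,b}$. Increasing functions of $\omega$ are positively correlated.
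* **Ding–Song–Sun** [DSS, Theorem 1.1]. For $b\ge0$ and every $g\in\mathbb R^V$, we have $\langle\sigma_a\rangle_{G,g+b}-\langle\sigma_a\rangle_{G,g-b}\le\langle\sigma_a\rangle_{G,b}-\langle\sigma_a\rangle_{G,-b}$. By spin-flip symmetry this reads
$$\tfrac12\bigl(\langle\sigma_a\rangle_{G,b+g}+\langle\sigma_a\rangle_{G,b-g}\bigr)\le\langle\sigma_a\rangle_{G,b}. \tag{2.1}$$

The next two lemmas are standard (compare [Le, FP]). We include proofs.

**Lemma 6.** *Let $b,k\ge0$. Write $\langle\cdot\rangle^\pm=\langle\cdot\rangle_{G,b\pm k}$ and $\delta_x=\langle\sigma_x\rangle^+-\langle\sigma_x\rangle^-$. Then:*

(i) *$\delta_x$ is nonincreasing in each $b_y$;*

(ii) *$|\langle\sigma_x\rangle^-|\le\langle\sigma_x\rangle^+$, and*
$$\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\sigma_y\rangle^-\ge\bigl|\langle\sigma_x\rangle^+\langle\sigma_y\rangle^--\langle\sigma_x\rangle^-\langle\sigma_y\rangle^+\bigr| .$$

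*Proof.* Sample $\sigma$ and $\sigma'$ independently from $\langle\cdot\rangle^+$ and $\langle\cdot\rangle^-$. Put $s=(\sigma+\sigma')/2$, $t=(\sigma-\sigma')/2$ and $D=\{x:t_x\ne0\}$. Given $D$, the configurations $t|_D$ and $s|_{V\setminus D}$ are independent Ising models with couplings $2J$ and respective fields $2k$ and $2b$. The probability of $D$ is proportional to the product $Z_k(D)Z_b(V\setminus D)$ of their partition functions.

For $x\notin D$,
$$\frac{Z_k(D\cup\{x\})}{Z_k(D)}=2\Bigl\langle\cosh\Bigl(2k_x+2\sum_{e=xy,\ y\in D}J_et_y\Bigr)\Bigr\rangle_D ,$$
where $\langle\cdot\rangle_D$ is the law of $t|_D$. Expanding $\cosh$ and using Griffiths' inequalities shows that this ratio increases with $D$. So $\log Z_k(D)$ is supermodular, and likewise $\log Z_b(V\setminus D)$. The law of $D$ therefore satisfies the FKG lattice condition.

By Griffiths' inequalities, $\mathbb E[t_x\mid D]$ is nonnegative and increasing in $D$, while $\mathbb E[s_y\mid D]$ is nonnegative and decreasing. Hence
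$$0\le\mathbb E[t_xs_y]\le\mathbb E[t_x]\,\mathbb E[s_y].$$
The upper bound gives (i), because $\partial\delta_x/\partial b_y=4\operatorname{Cov}(t_x,s_y)$. Statement (ii) says that $\mathbb E s_x$, $\mathbb E t_x$, $\mathbb E[t_xs_y]$ and $\mathbb E[t_ys_x]$ are nonnegative. ∎

**Lemma 7.** *Let $\mu^+$ and $\mu^-$ be laws of spin configurations, with $\mu^+$ stochastically dominating $\mu^-$. Put $\delta_z=\mu^+(\sigma_z)-\mu^-(\sigma_z)$. Suppose that under both laws the conditional mean of $\sigma_x$, given the other spins, is $\tanh(b_x+\sum_zJ_{xz}\sigma_z)$, with $b_x,J_{xz}\ge0$. Put $R=b_x+\sum_zJ_{xz}$. Then for each neighbour $y$ of $x$,*
$$\delta_x\ge\tfrac12\bigl[\tanh R-\tanh(R-2J_{xy})\bigr]\,\delta_y .$$

Boundary spins are regarded here as deterministic coordinates of the configuration.

*Proof.* Couple $\sigma\sim\mu^+$ and $\sigma'\sim\mu^-$ so that $\sigma\ge\sigma'$. Let $w=b_x+\sum_{z\ne y}J_{xz}\sigma_z$. Then
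$$\delta_x\ge\mathbb E\bigl[\tanh(w+J_{xy}\sigma_y)-\tanh(w+J_{xy}\sigma'_y)\bigr].$$
The function $\tanh(w+J_{xy})-\tanh(w-J_{xy})$ is even in $w$ and decreasing in $|w|$. Since $|w|\le R-J_{xy}$, the claim follows. ∎

## 3. Proof of Theorem 5

For $\theta\in[0,1)^{\partial S}$, let $f(\theta)$ be the magnetization of $a$ in $G[S]$ with the field
$$x\mapsto b_x+\sum_{e=xy\in\partial S}\operatorname{artanh}\theta_e .$$
Let $(\omega,\sigma)$ be the Edwards–Sokal coupling on the whole graph $G$. Let $X_y$ be the indicator that $y$ is connected to the ghost in $\omega$. For $e=xy\in\partial S$ put $\Theta_e=X_y\tanh J_e$, and let $\bar\theta=\mathbb E\Theta$. Since $\mathbb EX_y=\langle\sigma_y\rangle_{G,b}$, the theorem asserts that $\langle\sigma_a\rangle_{G,b}\le f(\bar\theta)$.

**Step 1: $\langle\sigma_a\rangle_{G,b}\le\mathbb Ef(\Theta)$.** Conditioning on the spins outside $S$ gives
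$$\langle\sigma_a\rangle_{G,b}=\mathbb E\bigl[\langle\sigma_a\rangle_{G[S],\,b+j(\sigma)}\bigr],\qquad j_x(\sigma)=\sum_{e=xy\in\partial S}J_e\sigma_y .$$
The right side is the expectation of a fixed function of the outside spins. We evaluate it in the coupling. Write $j=k+g$, where
$$k_x=\sum_{e=xy\in\partial S}J_eX_y,\qquad g_x=\sum_{e=xy\in\partial S}J_e(1-X_y)\sigma_y .$$
Given $\omega$, the field $k$ is deterministic and nonnegative, and $g$ has the same law as $-g$. By (2.1), applied on $G[S]$ with $b+k$ in place of $b$,
$$\mathbb E\bigl[\langle\sigma_a\rangle_{G[S],\,b+k+g}\bigm|\omega\bigr]\le\langle\sigma_a\rangle_{G[S],\,b+k}=f(\Theta).$$

**Step 2: all second partial derivatives of $f$ are nonpositive.** For distinct edges $e=xy$ and $e'=x'y'$ of $\partial S$, possibly with $x=x'$, GHS gives
$$\partial_e\partial_{e'}f=\frac1{(1-\theta_e^2)(1-\theta_{e'}^2)}\,\frac{\partial^2\langle\sigma_a\rangle}{\partial b_x\partial b_{x'}}\le0 .$$
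For the diagonal terms, let $\langle\cdot\rangle_0$ be the measure with $\theta_e$ set to $0$. Restoring $\theta_e$ multiplies the weights by a constant times $1+\theta_e\sigma_x$. Hence
$$f=\frac{\langle\sigma_a\rangle_0+\theta_e\langle\sigma_a\sigma_x\rangle_0}{1+\theta_e\langle\sigma_x\rangle_0},\qquad \partial_e^2f=-\frac{2\langle\sigma_x\rangle_0\bigl(\langle\sigma_a\sigma_x\rangle_0-\langle\sigma_a\rangle_0\langle\sigma_x\rangle_0\bigr)}{(1+\theta_e\langle\sigma_x\rangle_0)^3}\le0 .$$

**Step 3: $\mathbb Ef(\Theta)\le f(\bar\theta)$.** Step 2 does not make $f$ concave, so Jensen's inequality is unavailable. We use positive association instead, in the spirit of the supermodular comparison of [CV].

For $r\in[0,1]$ let $\Theta^r=(1-r)\bar\theta+r\Theta$. Then
$$\frac d{dr}\mathbb Ef(\Theta^r)=\sum_{e\in\partial S}\operatorname{Cov}\bigl(\Theta_e,\ \partial_ef(\Theta^r)\bigr).$$
Each $\Theta_e$ is increasing in $\omega$. By Step 2, each $\partial_ef(\Theta^r)$ is decreasing in $\omega$. So every covariance is nonpositive, and integrating over $r$ finishes the proof. ∎

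## 4. The wall free energy in finite volume

Let $W_n=W\cap\Lambda_{n,N}$. Let $\ell_n=2(d-1)(2n+1)^{d-2}$ be the number of edges between $W_n$ and $W\setminus W_n$. With $Z^\pm_{n,N}(h)$ the partition functions, define
$$F_{n,N}(h)=\log\frac{Z^+_{n,N}(h)}{Z^-_{n,N}(h)},\qquad \delta^{n,N}_x(h)=\langle\sigma_x\rangle^+_{n,N}-\langle\sigma_x\rangle^-_{n,N}\in[0,2].$$
Then
$$F_{n,N}(0)=0,\qquad F'_{n,N}(h)=\beta\sum_{x\in W_n}\delta^{n,N}_x(h). \tag{4.1}$$
The two boundary conditions act as fields $\pm k$ with $k\ge0$. By Lemma 6(i), $F_{n,N}$ is therefore nondecreasing and concave on $[0,\infty)$, and $\Delta$ is nonincreasing.

If $\Delta(h)=0$, Lemma 7 shows that $\langle\sigma_x\rangle^+=\langle\sigma_x\rangle^-$ for all $x$. The two states are stochastically ordered, so they coincide. Thus $\Delta(h)=0$ is equivalent to complete wetting.

By FKG, $\delta_x^{n,N}$ decreases as the box grows. For $x\in W_n$ it is at least $\Delta(h)$. It is at most $\delta_o^{M,M}$ whenever $(x-o)+\Lambda_{M,M}\subset\Lambda_{n,N}$. Its average over $W_n$ therefore tends to $\Delta(h)$, and dominated convergence gives
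$$\lim_{n,N\to\infty}\frac{F_{n,N}(h)}{\beta|W_n|}=\psi(h). \tag{4.2}$$

Sending $h\to\infty$ freezes the first layer to $+1$. The second layer then sees a wall with field $1$. Accounting for the $\ell_n$ lateral edges of the frozen layer, we get
$$F_{n,N}(\infty)=F_{n,N-1}(1)+2\beta\ell_n\qquad(N\ge2). \tag{4.3}$$

Finally, let $G_{n,N}$ be the graph obtained from $\mathbb H$ by contracting $\mathbb H\setminus\Lambda_{n,N}$ to one vertex $a$ and deleting loops. Give every edge the coupling $\beta$. Put the field $\beta h$ on $W_n$ and zero field elsewhere. The spin $\sigma_a$ chooses the boundary condition, so
$$F_{n,N}(h)=\log\frac{\mathbb P(\sigma_a=+1)}{\mathbb P(\sigma_a=-1)}=2\operatorname{artanh}\langle\sigma_a\rangle . \tag{4.4}$$
For arbitrary fields on $G_{n,N}$, the derivative of these log-odds with respect to the field at any vertex $x$ is
$$\langle\sigma_x\mid\sigma_a=+1\rangle-\langle\sigma_x\mid\sigma_a=-1\rangle\in[0,2]. \tag{4.5}$$

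## 5. Proof of Theorem 1

Let $m_L$ be the magnetization at the centre of $\{-L,\dots,L\}^d$ with plus boundary condition. Define $h_L$ by $\tanh(\beta h_L)=m_L\tanh\beta$. As $L\to\infty$, we have $m_L\downarrow m^*$ and $h_L\downarrow h_*$.

**Proposition 8.** *For $L\ge1$ there is $C=C(d,\beta,L)$ with the following property. For every $n\ge2L$ there is $N\in\{L+1,\dots,n\}$ such that*
$$F_{n,N}(\infty)\le F_{n,N}(h_L)+Cn^{d-2}.$$

*Proof.* We first show that for every $N\ge L$,
$$F_{n,N+L+1}(1)\le F_{n,N}(h_L)+2\beta(2L+1)\ell_n. \tag{5.1}$$

Take $G=G_{n,N+L+1}$ with $h=1$, and renumber its layers $-L,\dots,N$. The field $b$ equals $\beta$ on layer $-L$ and vanishes elsewhere. It acts as a layer of plus spins at height $-L-1$.

Apply Theorem 5 to $S=\Lambda_{n,N}\cup\{a\}$. Then $G[S]=G_{n,N}$, and $b$ vanishes on $S$. The field $u$ is supported on $W_n\cup\{a\}$, and it is bounded as follows.

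* Let $x=(v,1)$ with $\|v\|_\infty\le n-L$. Its only neighbour outside $S$ is $y=(v,0)$. The cube of radius $L$ around $y$ lies in the box, so $\langle\sigma_y\rangle_{G,b}\le m_L$ by FKG. Hence $u_x\le\beta h_L$.
* There are at most $L\ell_n$ other sites in $W_n$, and $u_x\le\beta$ at each of them.
* There are $(L+1)\ell_n$ edges from $a$ to the layers $-L,\dots,0$. Hence $u_a\le\beta(L+1)\ell_n$.

By Theorem 5 and (4.4), $F_{n,N+L+1}(1)$ is at most the log-odds of $\sigma_a$ in $G_{n,N}$ with field $u$. By (4.5), these log-odds are at most the right side of (5.1). This proves (5.1).

By (4.1), $0\le F_{n,M}(1)\le2\beta|W_n|$ for every $M$. Telescoping gives
$$\sum_{N=L+1}^n\bigl[F_{n,N-1}(1)-F_{n,N+L+1}(1)\bigr]\le2\beta(L+2)|W_n| .$$
The sum has at least $n/2$ terms, so one of them is at most $4\beta(L+2)|W_n|/n$. For that $N$, combine this bound with (4.3) and (5.1). ∎

**Complete wetting.** Fix $h>h_*$ and choose $L$ with $h_L<h$. Let $n$ and $N$ be as in Proposition 8. For $x\in W_n$ we have $\Lambda_{n,N}\subset(x-o)+\Lambda_{2n,2n}$, so $\delta_x^{n,N}\ge\delta_o^{2n,2n}$. By concavity and (4.1),
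$$\beta(h-h_L)\,|W_n|\,\delta_o^{2n,2n}(h)\le F_{n,N}(h)-F_{n,N}(h_L)\le Cn^{d-2}.$$
By monotonicity in the box, it follows that
$$\delta_o^{n,n}(h)\le C'/n\qquad\text{for all }n\ge1. \tag{5.2}$$
Thus $\Delta(h)=0$. This proves $h_w\le h_*$.

**The film.** Applying Lemma 7 along the vertical axis, (5.2) gives $\delta^{n,n}_{(0,z)}\le C^z/n$ for some $C=C(d,\beta,h)$. To obtain (1.3), it remains to show that $\langle\sigma_x\rangle^+_{n,n}\ge m^*$ for $x\in\Lambda_{n,n}$.

Let $G$ be the cube $\{-n-L,\dots,n+L\}^d$, with the plus boundary condition encoded as a field $b\ge0$. Let $S$ be its intersection with $\mathbb H$. Theorem 5 gives
$$m^*\le\langle\sigma_x\rangle_{G,b}\le\langle\sigma_x\rangle_{G[S],\,b+u}.$$
Inside $\Lambda_{n,n}$, the field $b+u$ is at most $\beta h_L<\beta h$ on $W_n$ and vanishes elsewhere. Fix the spins of $S\setminus\Lambda_{n,n}$ to $+1$ and raise the field on $W_n$ to $\beta h$. By FKG, the right side is at most $\langle\sigma_x\rangle^+_{n,n}$. ∎

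**A bound on the surface tension.** Let $m_s$ be the value of $\langle\sigma_o\rangle^+$ at $h=0$, that is, the spontaneous magnetization at a free surface. Then $\Delta(0)=2m_s$, and $m_s\le m^*$ by Griffiths' inequalities. Since $\Delta$ is nonincreasing,
$$\psi(h)\le2hm_s\le2hm^*. \tag{5.3}$$
With $\tau=\psi(h_w)$, Theorem 1 gives $\tau\le2m^*m_s$. This sharpens the inequality $\tau\le2(m^*)^2$ of Bricmont, Lebowitz and Pfister [BLP].

## 6. Proof of Theorem 3

Choose $r\in(0,1)$ so close to $1$ that the number $\bar h$ defined by $e^{-2\beta\bar h}=\mathbb Ee^{-2\beta rh_o}$ satisfies $\tanh(\beta\bar h)>m^*$. Choose $L$ with $m_L\le\tanh(\beta\bar h)$, and take $n,N$ as in Proposition 8.

Let $\Phi(\mathbf h)=\log(Z^+/Z^-)$ in the box $\Lambda_{n,N+1}$, with surface coupling $J_s$ and wall fields $\mathbf h=(h_x)$. As in (4.4), $\Phi\ge0$ is the log-odds of the contracted spin $\sigma_a$.

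**Upper bound.** Sending all the fields to infinity gives
$$\Phi(\mathbf h)\le F_{n,N}(1)+2\beta J_s\ell_n\le F_{n,N}(\infty)+2\beta J_s\ell_n. \tag{6.1}$$

**Lower bound for the constant field $\bar h$.** By Griffiths' inequalities, setting $J_s=0$ can only decrease $\Phi(\bar h)$. The spins of the first layer can then be summed out. This leaves a wall field $h'$ on the second layer, where $\tanh(\beta h')=\tanh\beta\,\tanh(\beta\bar h)$. Thus $h'\ge h_L$, and
$$\Phi(\bar h)\ge F_{n,N}(h_L). \tag{6.2}$$

**Lower bound for random fields.** Let $P=(1+e^\Phi)^{-1}$ be the probability that $\sigma_a=-1$. As a function of a single variable $v=e^{-2\beta h_x}$, it has the form $(A+A'v)/(B+B'v)$ with positive coefficients. It is nondecreasing by FKG, and a nondecreasing function of this form is concave.

Jensen's inequality, applied to one independent coordinate at a time, gives $\mathbb EP(r\mathbf h)\le P(\bar h)$. Hence
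$$\mathbb E\Phi(r\mathbf h)+\log2\ \ge\ -\mathbb E\log P(r\mathbf h)\ \ge\ -\log P(\bar h)\ \ge\ \Phi(\bar h). \tag{6.3}$$

**Conclusion.** By (6.1)–(6.3) and Proposition 8,
$$\mathbb E[\Phi(\mathbf h)-\Phi(r\mathbf h)]\le Cn^{d-2}.$$
Let $\delta_x(\mathbf h)=\langle\sigma_x\rangle^+-\langle\sigma_x\rangle^-$ in infinite volume. Lemma 6(i) and monotonicity in the box give
$$\Phi(\mathbf h)-\Phi(r\mathbf h)\ge\beta(1-r)\sum_{x\in W_n}h_x\delta_x(\mathbf h).$$
Take expectations, use translation invariance, and let $n\to\infty$. We obtain $\mathbb E[h_x\delta_x(\mathbf h)]=0$ for every $x\in W$.

Almost surely some $h_x$ is positive, and $\delta_x(\mathbf h)=0$ at that site. By Lemma 7, $\delta_y(\mathbf h)=0$ for all $y$, so the two states coincide. The last assertion of the theorem follows from $m^*\to0$ as $\beta\downarrow\beta_c$, which is classical for $d=2$. ∎

## 7. Proof of Theorem 4

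### Part (a)

We interpolate between the wall and its translate by one layer. The comparison of two partial derivatives is in the spirit of Aizenman and Grimmett [AG].

Let $\Phi(\lambda,\eta)=\log(Z^+/Z^-)$ in $\Lambda_{n,n}$, with a field $\lambda\ge0$ on the first layer and a field $\eta\in\mathbb R$ on the second. The factor $\beta$ is absorbed into these fields, so $\Phi(\beta,0)=F_{n,n}(1)$. Apply Lemma 7 to each $x\in W_n$ and the site above it. This gives
$$\partial_\lambda\Phi\ge c(\lambda)\,\partial_\eta\Phi,\qquad c(\lambda)=\tfrac12\bigl[\tanh(\lambda+(2d-1)\beta)-\tanh(\lambda+(2d-3)\beta)\bigr].$$
So $\Phi$ is nondecreasing along the curve $\eta(\lambda)=-\int_\beta^\lambda c$. Define $h_0$ by $\beta h_0=\beta+\eta(\infty)$. Then
$$2\beta(1-h_0)=\int_{(2d-2)\beta}^{2d\beta}(1-\tanh w)\,dw=\log\frac{1+\varepsilon}{1+\varepsilon e^{-4\beta}},$$
and in particular $0<h_0<1$.

As $\lambda\to\infty$ the first layer freezes, and the total field on the second layer tends to $\beta h_0$. As in (4.3), we obtain
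$$F_{n,n}(1)\le F_{n,n-1}(h_0)+2\beta\ell_n .$$
By (4.2), $\psi(1)\le\psi(h_0)$. So $\Delta$ vanishes on $(h_0,1)$, and $h_w\le h_0$. ∎

### A lower bound on $\psi(h_w)$

Let $m(K)$ be the spontaneous magnetization on $\mathbb Z^d$ with coupling $\beta$ on horizontal edges and $K$ on vertical edges. We claim that
$$\beta\psi(h_w)=\beta\psi(1)\ge2\int_0^\beta m(K)^2\,dK. \tag{7.1}$$
The equality holds because $h_w\le1$. For the inequality we adapt an argument of Lebowitz and Pfister [LP].

Let $\Phi(K)=\log(Z^+/Z^-)$ in $\Lambda_{n,n}$ with these couplings and with the field $K$ on $W_n$. Then $\Phi(0)=0$ and $\Phi(\beta)=F_{n,n}(1)$. Regard the field as a coupling to spins $+1$ at height $0$.

Fix a column, with spins $\sigma_0,\dots,\sigma_{n+1}$. Its contribution to $\Phi'(K)$ is
$$\sum_{z=0}^n\bigl(\langle\sigma_z\sigma_{z+1}\rangle^+-\langle\sigma_z\sigma_{z+1}\rangle^-\bigr).$$
Put $p_z=\langle\sigma_z\rangle^+>0$ and $r_z=\langle\sigma_z\rangle^-/p_z$. Then $p_z\ge m(K)$, $r_0=1$ and $r_{n+1}=-1$. By Lemma 6(ii), the term with index $z$ is at least $p_zp_{z+1}|r_z-r_{z+1}|$; for $z=0$ and $z=n$ this is an equality. Each column therefore contributes at least $2m(K)^2$. Integrating over $K$ and using (4.2) proves (7.1).

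### Part (b)

Here $d\ge3$, $\beta$ is large, and $C$ depends only on $d$. We first bound $m(K)$ uniformly in $K\in[0,\beta]$.

Work in a finite box with plus boundary condition, and write $\sigma_e=\sigma_x\sigma_y$ for $e=xy$. For any set $\Gamma$ of edges,
$$\mathbb P(\sigma_e=-1\text{ for all }e\in\Gamma)\le e^{-2\sum_{e\in\Gamma}J_e}. \tag{7.2}$$
Indeed, let $\langle\cdot\rangle_0$ be the measure with the couplings on $\Gamma$ removed. Divide the left side of (7.2) by the probability that $\sigma_e=1$ on all of $\Gamma$. The result is
$$e^{-2\sum_{\Gamma}J_e}\,\frac{\langle\prod_\Gamma(1-\sigma_e)\rangle_0}{\langle\prod_\Gamma(1+\sigma_e)\rangle_0},$$
and the last ratio is at most $1$ by Griffiths' first inequality.

Every minus spin is surrounded, within its own horizontal layer, by a Peierls contour of disagreeing horizontal edges. There are at most $C^j$ contours with $j$ edges around a given site. The smallest has $2(d-1)$ edges. If the spin has a horizontal minus neighbour, its contour has at least $4d-6\ge2d$ edges.

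Now suppose the spin at the origin is $-1$. There are three cases, each estimated by (7.2).

* All $2d$ neighbours are plus. This has probability at most $\varepsilon e^{-4K}$.
* Some horizontal neighbour is minus. This has probability at most $C\varepsilon e^{-4\beta}$.
* Some vertical neighbour is minus. There are then contours in two different layers, so this has probability at most $C\varepsilon^2$.

Hence $1-m(K)\le2\varepsilon e^{-4K}+C\varepsilon e^{-4\beta}$. Using $m^2\ge1-2(1-m)$ in (7.1), we get
$$\beta\psi(h_w)\ge2\beta-2\varepsilon-C\beta\varepsilon e^{-4\beta}. \tag{7.3}$$
Put $\rho=2\beta(1-h_w)\ge0$. Since $\psi(h)\le2h$, (7.3) gives $\rho\le3\varepsilon$.

Next, conditioning on the neighbours of $o$ gives
$$\Delta(h)\le\tanh\bigl((2d-1+h)\beta\bigr)+\tanh\bigl((2d-1-h)\beta\bigr).$$
Integrating this and using $\rho\le3\varepsilon$,
$$\begin{aligned}\beta\psi(h_w)&\le\log\frac{\cosh((2d-1+h_w)\beta)}{\cosh((2d-1-h_w)\beta)}=2\beta-\rho+\log\frac{1+\varepsilon e^{\rho-4\beta}}{1+\varepsilon e^{-\rho}}\\&\le2\beta-\rho-\varepsilon+C\varepsilon e^{-4\beta}.\end{aligned}$$
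Comparing with (7.3) gives $\rho\le\varepsilon+C\beta\varepsilon e^{-4\beta}$. Part (a) gives the matching lower bound. ∎

### Part (c)

Write $m_d^*$ for the spontaneous magnetization in dimension $d$. By Griffiths' inequalities, $m(K)\ge m(0)=m^*_{d-1}(\beta)$. Then (7.1), (5.3) and Theorem 1 give
$$\Bigl(\frac{m^*_{d-1}(\beta)}{m^*_d(\beta)}\Bigr)^2\le\frac{h_w(\beta)}{m_d^*(\beta)}\le1 .$$
By [BKLS], $m_d^*(\alpha/2d)$ converges to the positive root of $m=\tanh(\alpha m)$. This root is continuous in $\alpha>1$, and $m^*_{d-1}$ is monotone in $\beta$. So $m^*_{d-1}(\alpha/2d)$ has the same limit. ∎

## 8. What remains open

We have not shown that $h_w$ is monotone in $\beta$, so we do not claim that one can take $\beta_1=\beta_2$ in Corollary 2. Our results also do not determine the order of the wetting transition, or establish the layering transitions predicted in [ADM].

## References

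[Ab] D. B. Abraham, Solvable model with a roughening transition for a planar Ising ferromagnet, *Phys. Rev. Lett.* 44 (1980).

[ADM] K. S. Alexander, F. Dunlop, S. Miracle-Solé, Layering in the Ising model, arXiv:0911.2105.

[ADS] M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).

[AF] M. Aizenman, R. Fernández, On the critical behavior of the magnetization in high-dimensional Ising models, *J. Stat. Phys.* 44 (1986).

[AG] M. Aizenman, G. Grimmett, Strict monotonicity for critical points in percolation and ferromagnetic models, *J. Stat. Phys.* 63 (1991).

[Ba] A. G. Basuev, Ising model in half-space: a series of phase transitions in low magnetic fields, *Theor. Math. Phys.* 153 (2007).

[BIV] T. Bodineau, D. Ioffe, Y. Velenik, Rigorous probabilistic analysis of equilibrium crystal shapes, *J. Math. Phys.* 41 (2000).

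[BKLS] J. Bricmont, H. Kesten, J. L. Lebowitz, R. H. Schonmann, A note on the Ising model in high dimensions, *Comm. Math. Phys.* 122 (1989).

[BLP] J. Bricmont, J. L. Lebowitz, C.-E. Pfister, On the surface tension of lattice systems, *Ann. New York Acad. Sci.* 337 (1980).

[Ca] J. W. Cahn, Critical point wetting, *J. Chem. Phys.* 66 (1977).

[Ch] J. T. Chalker, The pinning of an interface by a planar defect, *J. Phys. A* 15 (1982).

[CV] T. C. Christofides, E. Vaggelatou, A connection between supermodular ordering and positive/negative association, *J. Multivariate Anal.* 88 (2004).

[DSS] J. Ding, J. Song, R. Sun, A new correlation inequality for Ising models with external fields, *Probab. Theory Relat. Fields* 186 (2023); arXiv:2107.09243.

[DV] J.-D. Deuschel, Y. Velenik, Non-Gaussian surface pinned by a weak potential, *Probab. Theory Relat. Fields* 116 (2000).

[FP] J. Fröhlich, C.-E. Pfister, Semi-infinite Ising model I, II, *Comm. Math. Phys.* 109 (1987) and 112 (1987).

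[FV] S. Friedli, Y. Velenik, *Statistical Mechanics of Lattice Systems*, Cambridge University Press, 2017.

[GHS] R. B. Griffiths, C. A. Hurst, S. Sherman, Concavity of magnetization of an Ising ferromagnet in a positive external field, *J. Math. Phys.* 11 (1970).

[Gr] G. Grimmett, *The Random-Cluster Model*, Springer, 2006.

[IV] D. Ioffe, Y. Velenik, Low-temperature interfaces: prewetting, layering, faceting and Ferrari–Spohn diffusions, arXiv:1611.00658.

[La] H. Lacoin, Wetting and layering for Solid-on-Solid I: identification of the wetting point and critical behavior, arXiv:1703.06162.

[Le] J. L. Lebowitz, GHS and other inequalities, *Comm. Math. Phys.* 35 (1974); Coexistence of phases in Ising ferromagnets, *J. Stat. Phys.* 16 (1977).

[Li] E. H. Lieb, A refinement of Simon's correlation inequality, *Comm. Math. Phys.* 77 (1980).

[LP] J. L. Lebowitz, C.-E. Pfister, Surface tension and phase coexistence, *Phys. Rev. Lett.* 46 (1981).

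[Si] B. Simon, Correlation inequalities and the decay of correlations in ferromagnets, *Comm. Math. Phys.* 77 (1980).

[Siu] B. B. Siu, *Upper Bounds on the Magnetization of Ferromagnetic Ising Models*, Ph.D. thesis, Caltech, 1984.

[Th] C. J. Thompson, Upper bounds for Ising model correlation functions, *Comm. Math. Phys.* 24 (1971).
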